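# A sharp computational threshold for repulsive Gibbs point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fugacity at which sampling from a repulsive Gibbs point process on regions of Euclidean space becomes intractable. For potentials $\beta\varphi$ of a fixed shape $\varphi$ and small strength $\beta$, we determine this fugacity to leading order. It equals $z_c(\varphi)/\beta$, where $z_c(\varphi)$ solves an explicit variational problem. Below it, birth–death dynamics samples in polynomial time, also for potentials of unbounded range. Above it, for bounded-range potentials in every dimension $d\ge2$, sampling and approximate counting are impossible in polynomial time unless $\mathrm{NP}=\mathrm{RP}$. Consequently, the constant $e$ in the known algorithmic bound $e/C_\phi$ is optimal. We also prove that the hard-sphere model is intractable at large constant fugacity in every dimension $d\ge 2$. To our knowledge, these are the first hardness results for Gibbs point processes in Euclidean space.

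## 1 Introduction

A Gibbs point process is a Poisson process reweighted by pair interactions. It is the standard model of a classical gas and a common model for point patterns in spatial statistics. Its best-known examples, the hard-sphere model and the Strauss process, are *repulsive*: no interaction increases the weight of a configuration.

The basic computational problems are to draw a sample and to estimate the partition function. For the discrete counterpart, the hard-core model on graphs of bounded degree, the boundary of tractability is known. Both problems are easy below the uniqueness threshold of the regular tree [20] and NP-hard above it [17, 18].

In the continuum, only the first half of this picture exists. Friedrich, Göbel, Katzmann, Krejca and Pappik [5] gave polynomial-time algorithms for all regions and all repulsive potentials $\phi$ at fugacity $\lambda<e/C_\phi$, where $C_\phi$ is the temperedness constant. For bounded range, Michelen and Perkins [15] reach $e/\Delta_\phi$, where $\Delta_\phi\le C_\phi$ is the potential-weighted connective constant; see also [13]. Building on Kondratiev, Kuna and Ohlerich [12], Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [8] recently reached the spectral threshold $\lambda_{\rm spec}$. This is the reciprocal of the largest negative excursion of the Fourier transform of $1-e^{-\phi}$.

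It has remained open whether any of these bounds marks a real barrier. The discrete hardness proofs do not transfer, because their gadgets are expanders, which cannot be realized by a fixed bounded-range potential in a fixed dimension. The closest result we know is the hardness of the hard-core model on planar graphs at large fugacity, due to Goldberg, Jerrum and McQuillan [9].

**Our contributions.** We locate the computational threshold of weak repulsive potentials, separately for each shape, by a new mixing bound and a matching hardness result. Weak potentials are the continuum analogue of graphs of large degree. The hardness proof rests on a general criterion: a single sufficiently bistable region makes the model intractable. The criterion also applies to hard spheres.

### 1.1 Gibbs point processes

A *potential* is an even measurable function $\phi\colon\mathbb R^d\to[0,\infty]$, and $C_\phi=\int(1-e^{-\phi})$. A *region* $V$ is a finite union of axis-parallel boxes with rational corners, given as a list of disjoint boxes. Its volume is $|V|$. The Gibbs point process on $V$ at fugacity $\lambda$ has density proportional to $e^{-H}$ with respect to the Poisson process of intensity $\lambda$ on $V$, where $H(\eta)=\sum_{\{x,y\}\subseteq\eta}\phi(x-y)$. Its partition function is
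$$\Xi_V=\sum_{k\ge0}\frac{\lambda^k}{k!}\int_{V^k}e^{-H(x)}\,dx .$$

As in [5], the input is the region, while $\phi$ and $\lambda$ are fixed. The two tasks are to sample within total variation distance $\varepsilon$, and to compute $\Xi_V$ within a factor $1\pm\varepsilon$ with probability $2/3$. An algorithm is efficient if it runs in time polynomial in the input length, $|V|$ and $1/\varepsilon$.

- We call $(\phi,\lambda)$ *tractable* if both tasks have efficient algorithms. As usual, real arithmetic, uniform random numbers and evaluations of $\phi$ have unit cost.
- We call $(\phi,\lambda)$ *hard* if an efficient randomized Turing machine for either task implies $\mathrm{NP}=\mathrm{RP}$. Here a sampler only needs to report which of the listed boxes are empty.

### 1.2 The threshold for weak potentials

A *shape* is a bounded, integrable potential $\varphi$ that is not almost everywhere zero. A *profile* is a bounded measurable function $\rho\ge0$ with bounded support. We call a profile *stable* if
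$$\int\rho v^2+\langle \rho v,\varphi*(\rho v)\rangle\ge0\qquad\text{for all bounded measurable }v .$$
We define
$$z_c(\varphi)=\inf\big\{\|\rho\, e^{\varphi*\rho}\|_\infty:\ \rho\text{ is an unstable profile}\big\}\in(0,\infty].$$
In mean-field theory, $\rho e^{\varphi*\rho}$ is the local fugacity that sustains the density $\rho$. So $z_c$ is the least fugacity that can sustain an unstable density.

**Theorem 1.1.** *Let $\varphi$ be a shape and let $z>0$.*

*(a) Suppose $z<z_c(\varphi)$. There are $\beta_0,c>0$ such that $(\beta\varphi,\lambda)$ is tractable for all $\beta\le\beta_0$ and $\lambda\le z/\beta$. Moreover, the birth–death dynamics has spectral gap at least $c$ on every region.*

*(b) Suppose $z>z_c(\varphi)$, $d\ge2$, and $\varphi$ is lower semicontinuous with bounded support. There is $\beta_0>0$ such that $(\beta\varphi,\lambda)$ is hard for all $\beta\le\beta_0$ and $\lambda\ge z/\beta$. Moreover, for some $c>0$, there are arbitrarily large regions on which the spectral gap is at most $\exp(-|V|^c)$.*

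Both parts apply to all continuous shapes of bounded support and to the Strauss process, where $\varphi$ is the indicator of the open unit ball. To compare $z_c$ with the known bounds, let $q=-\inf_\xi\int\varphi(x)\cos(\xi\cdot x)\,dx\ge0$. As $\beta\to0$, the bounds $e/C_\phi$ and $\lambda_{\rm spec}$ for $\phi=\beta\varphi$, multiplied by $\beta$, tend to $e/\|\varphi\|_1$ and $1/q$.

**Proposition 1.2.** *Always $z_c\ge e/\|\varphi\|_1$. If $q=0$, then $z_c=\infty$. If $q>0$, then*
$$\frac1q<z_c\le\frac1q\,e^{\|\varphi\|_1/q}.$$

Thus Theorem 1.1(a) asymptotically contains both known regimes and extends strictly past the spectral one. Also, $z_c$ is finite exactly when $\varphi$ is not positive definite. This is the criterion that Likos, Lang, Watzlawek and Löwen [14] proposed for the formation of cluster crystals.

#### Proving rapid mixing

The Bochner identity of [1, 12] gives a spectral gap whenever the birth rates form a uniformly stable profile in *every* configuration. The spectral threshold comes from the worst case, in which these rates are as large as $\lambda$. In a typical configuration they approximately solve the mean-field equation, and they are then stable by the definition of $z_c$. We show that the second-order term of the identity, which is usually discarded, pays for all atypical configurations.

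### 1.3 Algorithmic implications

The bound of [5] cannot be improved as a function of $C_\phi$, even for bounded-range potentials in the plane. Since $\Delta_\phi\le C_\phi$, the constant in the bound of [15] is optimal as well.

**Corollary 1.3.** *For all $d\ge2$ and $\varepsilon>0$, there is a bounded potential $\phi$ of bounded range such that $(\phi,\lambda)$ is hard for all $\lambda\ge(e+\varepsilon)/C_\phi$.*

Our last result concerns hard spheres, where $\phi(x)=\infty$ for $|x|<1$ and $\phi(x)=0$ otherwise.

**Theorem 1.4.** *There is an absolute constant $C$ such that, in every dimension $d\ge2$, the hard-sphere model is hard for all $\lambda\ge C\,3^d/C_\phi$.*

The model is tractable for $\lambda<\lambda_{\rm spec}=(e/2+o(1))^{d/2}/C_\phi$ [8]. So its computational threshold is $e^{\Theta(d)}/C_\phi$, unless $\mathrm{NP}=\mathrm{RP}$.

**Remark 1.5.** Theorem 1.1 is sharp in the limit $\beta\to0$; we do not determine the threshold exactly at fixed $\beta$. The base $3$ in Theorem 1.4 is not optimized. Our hard instances are porous regions, so the results do not address cubes. In particular, they do not settle whether hard spheres in $\mathbb R^d$ have a phase transition, which is open [2].

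### 1.4 A more general hardness result

Theorems 1.1(b) and 1.4 both follow from Theorem 4.2. It asks for one region with two phases that can be distinguished reliably at a few designated ports.

As in Sly's reduction [17], we use phases as Ising spins and join gadgets by many weak contacts. In place of expanders we use a recursion, in the spirit of Dyson's hierarchical model [4]. A square array of weakly joined gadgets is again a gadget, with less noise and twice the available coupling. Logarithmically many rounds give couplings of polynomial strength. No symmetry between the two phases is needed, because we rebalance them in every round. The balancing parameters take only logarithmically many bits, so the reduction can try all of them.

### 1.5 Organization of the technical details

Section 2 introduces the dynamics and the mean-field functional, and proves Proposition 1.2. Section 3 proves Theorem 1.1(a). Section 4 proves the hardness criterion. Sections 5 and 6 apply it to weak potentials and to hard spheres.

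## 2 Preliminaries

### 2.1 Birth–death dynamics

We identify a finite configuration $\eta$ with its counting measure and write
$$F_\eta(x)=e^{-(\phi*\eta)(x)}\in[0,1],\qquad D_xf(\eta)=f(\eta+x)-f(\eta).$$
The intensity $\lambda\mathbb 1_V$ may be replaced by any profile $\boldsymbol\lambda$. The resulting Gibbs measure $\mu$ satisfies the Georgii–Nguyen–Zessin (GNZ) identity
$$\mathbb E\sum_{x\in\eta}u(x,\eta-x)=\mathbb E\int b(x,\eta)\,u(x,\eta)\,dx,\qquad b(x,\eta)=\boldsymbol\lambda(x)F_\eta(x).$$

In the *birth–death dynamics*, particles are born at rate $b(x,\eta)\,dx$ and die at rate $1$. The dynamics is reversible with respect to $\mu$. Its generator $L$ has Dirichlet form $\mathcal E(f)=\mathbb E\int b\,(D_xf)^2dx$, and its spectral gap is $\inf\mathcal E(f)/\mathrm{Var}(f)$.

The following standard fact means that we only need to prove upper bounds for sampling and lower bounds for counting.

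**Lemma 2.1.** *An efficient sampler yields an efficient approximation of $\Xi_V$.*

*Proof.* Split $V$ into polynomially many boxes $Q_1,\dots,Q_m$ with $\lambda|Q_i|\le1$, and let $V_i=Q_1\cup\dots\cup Q_i$. The ratio $\Xi_{V_{i-1}}/\Xi_{V_i}$ is the probability that $Q_i$ is empty for the process on $V_i$. By repulsion, it is at least $1/e$. Estimate each ratio from samples and multiply. ∎

### 2.2 The mean-field functional

For a profile $a$ and densities $\rho$ that vanish where $a$ does, consider the classical functional (see [7])
$$\mathcal G_a(\rho)=\int\rho\Big(1+\log\frac a\rho\Big)-\frac12\langle\rho,\varphi*\rho\rangle .$$
Let $p(a)$ be its supremum and $\mathcal M(a)$ its set of maximizers. The map $h\mapsto p(ae^h)$ is a supremum of affine functions, and so it is convex.

**Lemma 2.2.**

1. *The set $\mathcal M(a)$ is nonempty. Its elements are stable and satisfy $\rho=ae^{-\varphi*\rho}$.*
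2. *Suppose $a_n\to a$ uniformly, with supports in a fixed bounded set. Then every sequence $\rho_n\in\mathcal M(a_n)$ has a subsequence converging uniformly to an element of $\mathcal M(a)$.*
3. *If $\mathcal M(a)=\{\rho\}$ and $h$ is bounded, then $\frac{d}{ds}p(ae^{sh})|_{s=0}=\langle h,\rho\rangle$.*
4. *No three distinct elements of $\mathcal M(a)$ are collinear.*

*Proof.* Replacing $\rho$ by $\min\{\rho,a\}$ does not decrease $\mathcal G_a$. The set $\{0\le\rho\le a\}$ is weakly compact in $L^2$. On it, the first term of $\mathcal G_a$ is weakly upper semicontinuous and the second is weakly continuous, so a maximizer exists. The first and second variations give the rest of item 1.

The functions $\varphi*\rho_n$ are bounded and equicontinuous. Also, $\mathcal G_a(ay)$ is continuous in $a$, uniformly over functions $0\le y\le1$. With item 1, this gives item 2.

For item 3, let $\rho_s\in\mathcal M(ae^{sh})$. Then $p(ae^{sh})-p(a)$ lies between $s\langle h,\rho\rangle$ and $s\langle h,\rho_s\rangle$, and $\rho_s\to\rho$ by item 2.

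For item 4, note that $\log\rho=\log a-\varphi*\rho$ on $\{a>0\}$ is an affine function of $\rho\in\mathcal M(a)$, whereas the logarithm is strictly concave. ∎

*Proof of Proposition 1.2.* Let $\rho e^{\varphi*\rho}\le z$ and put $t=\varphi*\rho$, so that $0\le t\le T:=z\|\varphi\|_1$. The operator $\mathcal Tv=\varphi*(\rho v)$ is self-adjoint on $L^2(\rho)$ and has a nonnegative kernel. Since $\rho t\le zte^{-t}\le z/e$, we have $\mathcal T^21\le T/e$. The Schur test gives $\|\mathcal T\|^2\le T/e$, so $\rho$ is stable when $T\le e$.

If $q=0$, every profile is stable. Let $q>0$. The quantity $-\langle\rho v,\varphi*(\rho v)\rangle$ is at most $\int\rho v^2t$, by $2|v(x)v(y)|\le v(x)^2+v(y)^2$. By Plancherel, it is also at most $\int\rho v^2\,qze^{-t}$. Hence $\rho$ is stable if, for some $\theta\in[0,1]$,
$$\theta t+(1-\theta)qze^{-t}\le1\quad\text{for all }t\in[0,T].$$
The left side is convex in $t$. For $z=1/q$ and small $\theta>0$, it is strictly below $1$ at both endpoints. This persists for slightly larger $z$, so $z_c>1/q$.

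Finally, choose $\xi$ attaining the infimum in the definition of $q$, and let $\rho$ equal a constant $\rho_0>1/q$ on a large cube. The function $v(x)=\cos(\xi\cdot x)$ shows that $\rho$ is unstable. Hence $z_c\le\rho_0e^{\rho_0\|\varphi\|_1}$. ∎

## 3 Sampling below the threshold

Throughout this section, $\phi=\beta\varphi$ and $\lambda\le z/\beta$. We put $T=z\|\varphi\|_1$ and $\Phi=\sup\varphi$. We start with the Bochner identity of [1, 12].

**Lemma 3.1.** *Let $f$ be bounded and write $v(x)=D_xf(\eta)$. Then*
$$\mathbb E(Lf)^2=\mathcal E(f)+\mathbb E\iint b(x,\eta)b(y,\eta)\big(1-e^{-\phi(x-y)}\big)v(x)v(y)\,dx\,dy+\mathcal R,$$
*where $\mathcal R=\mathbb E\iint b(x,\eta)\,b(y,\eta+x)\,(D_yD_xf)^2\,dx\,dy$.*

*Proof.* We have $-Lf=\sum_{x\in\eta}D_xf(\eta-x)-\int b\,v$. Square this and apply the GNZ identity to each sum. The diagonal terms give $\mathcal E(f)$. The remaining terms are integrals against $b(x,\eta)b(y,\eta)$ of
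$$e^{-\phi(x-y)}\big[D_xf(\eta+y)D_yf(\eta+x)-2v(x)D_yf(\eta+x)\big]+v(x)v(y).$$
Substitute $D_xf(\eta+y)=v(x)+D_yD_xf$, and use the symmetry in $x$ and $y$. ∎

Let $r=\beta b(\cdot,\eta)\le z$ be the rescaled birth rate. We measure its failure to solve the mean-field equation by
$$X_x(\eta)=(\varphi*r)(x)-\beta(\varphi*\eta)(x),\qquad Y_x=\max\{X_x,0\}\in[0,T].$$
The next lemma says that a function can concentrate where $Y_x$ is large only if it has a large Dirichlet form.

**Lemma 3.2.** *For bounded $f$,*
$$\mathbb E\int b(x,\eta)\,Y_x^2\,(D_xf)^2\,dx\le4\beta\Phi T(1+T)\,\big(\mathcal E(f)+\mathcal R\big).$$

*Proof.* Fix $x\in V$ and write $X=X_x$, $Y=Y_x$ and $G=D_xf$. The probability measure proportional to $b(x,\eta)\mu(d\eta)$ is a Gibbs measure with birth rate $b^x(y)=b(y,\eta+x)$. Denote its expectation by $\mathbb E^x$. Let
$$X'=\beta\int b^x(y)\varphi(x-y)\,dy-\beta(\varphi*\eta)(x).$$
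Then $0\le X-X'\le\beta\Phi T$. The GNZ identity for $\mathbb E^x$ gives
$$\mathbb E^x[X'\,YG^2]=-\beta\,\mathbb E^x\int b^x(y)\varphi(x-y)\,D_y(YG^2)\,dy .$$
Adding a particle decreases $X$, and by at most $\beta\Phi(1+T)$. Since $-D_y(G^2)\le2|G||D_yG|$, it follows that
$$-D_y(YG^2)\le\beta\Phi(1+T)G^2+2Y|G||D_yG| .$$
We have $\beta\int b^x\varphi(x-y)\,dy\le T$. By Cauchy–Schwarz,
$$\Big(\beta\int b^x\varphi(x-y)|D_yG|\,dy\Big)^2\le\beta\Phi T\int b^x(D_yG)^2dy .$$
Using $XY=Y^2$ and $2st\le s^2/2+2t^2$, we obtain
$$\mathbb E^x[Y^2G^2]\le\beta\Phi T(1+2T)\,\mathbb E^x[G^2]+\tfrac12\mathbb E^x[Y^2G^2]+2\beta\Phi T\,\mathbb E^x\!\int b^x(D_yG)^2dy .$$
Rearrange, multiply by $\mathbb E\,b(x,\eta)$, and integrate over $x$. ∎

*Proof of Theorem 1.1(a).* Choose $s>0$ with $(1+s)ze^{sT}<z_c$, and let $\delta=s/(1+s)$. If $\rho e^{\varphi*\rho}\le z$, then $\varphi*\rho\le T$, so $(1+s)\rho$ is stable. That is,
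$$\langle\rho u,\varphi*(\rho u)\rangle\ge-(1-\delta)\int\rho u^2\quad\text{for all bounded }u. \tag{1}$$

For every configuration, the profile $\rho=re^{-Y}$ satisfies $\rho e^{\varphi*\rho}\le re^{\varphi*r-Y}\le ze^{X-Y}\le z$. We apply (1) to it with $u=e^Yv$ and obtain
$$\langle rv,\varphi*(rv)\rangle\ge-(1-\delta)\int re^Yv^2 .$$
Since $|1-e^{-\beta\varphi}-\beta\varphi|\le\beta^2\Phi\varphi/2$, Lemma 3.1 yields
$$\mathbb E(Lf)^2\ge\mathbb E\int b\,v^2\Big(1-(1-\delta)e^{Y}-\frac{\beta\Phi T}2\Big)+\mathcal R .$$
Furthermore,
$$1-(1-\delta)e^Y\ge\delta-e^TY\ge\frac\delta2-\frac{e^{2T}}{2\delta}Y^2 .$$
By Lemma 3.2, for all sufficiently small $\beta$,
$$\mathbb E(Lf)^2\ge\Big(\frac\delta2-O(\beta)\Big)\mathcal E(f)+(1-O(\beta))\mathcal R\ge\frac\delta4\,\mathcal E(f),$$
where the implied constants depend only on $z$ and $\varphi$. Bounded functions form a core for $L$, and $\mathcal E$ vanishes only on constants. So the spectral gap is at least $c=\delta/4$.

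The empty configuration has probability at least $e^{-\lambda|V|}$. Started there, the dynamics is at time $t$ within total variation distance $e^{\lambda|V|/2-ct}$ of $\mu$. It therefore suffices to take $t=O(\lambda|V|+\log\varepsilon^{-1})$. To simulate the dynamics, propose uniform points of $V$ at rate $\lambda|V|$ and accept a proposal $x$ with probability $F_\eta(x)$. This takes polynomial time, if we abort in the unlikely event of too many proposals. Lemma 2.1 handles the partition function. ∎

## 4 Hardness from a single bistable region

In this section, $\phi$ is any potential and $\lambda>0$. We put $\kappa=\min\{1,\sup\phi\}$.

### 4.1 Blocks

Two sets *interact* if $\phi(x-y)\ne0$ for some $x$ in the first and $y$ in the second. A *port* is a region of the form $I\times P$, where $I$ is an interval. To *open it with load $s$* means to add $I'\times P$ to the region under construction, where $I'$ is the initial piece of $I$ with $\lambda|I'\times P|=s$.

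**Definition 4.1.** A *block of width $w$* consists of a region $B$, a measurable *label* $\sigma(\eta)\in\{\pm1\}$ for configurations in $B$, linearly independent rational *periods* $\omega_1,\omega_2$, and $10w$ ports. With $\omega_3=\omega_1$, these ports are:

- for each *type* $i\in\{1,2,3\}$, $w$ *outgoing* ports, and their translates by $-\omega_i$, the *incoming* ports;
- $2w$ positive and $2w$ negative *bias* ports.

The incoming ports of type 3 are called negative. All other incoming and outgoing ports are called positive.

Consider all translates of $B$ and of its ports by $\mathbb Z\omega_1+\mathbb Z\omega_2$, where an outgoing port of one translate is identified with the corresponding incoming port of its neighbor. We require that these sets are disjoint, and that two of them interact only if one is a translate of $B$ and the other is a port of that translate.

For the Gibbs point process on $B$, define
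$$m^\pm(x)=\mathbb E[F_\eta(x)\mid\sigma=\pm1],\qquad\Delta=\tfrac12(m^+-m^-).$$
Let $\psi(y)=\cosh y-1$. The *noise* of the block is
$$\nu(s)=\max_\pm\ \sup_t\ \mathbb E\big[\psi(\langle t,F_\eta-m^\pm\rangle)\mid\sigma=\pm1\big],$$
where $t$ ranges over signed measures on the ports with total variation at most $s$ on each port. We use two elementary facts. First, $\psi(\theta y)\le\theta^2\psi(y)$ for $|\theta|\le1$. Second, $e^y\le1+y+2\psi(y)$, so for such $t$,
$$\log\mathbb E\big[e^{\langle t,F_\eta-m^\pm\rangle}\mid\sigma=\pm1\big]\le2\nu(s). \tag{2}$$

Fix a rational $\gamma\in(0,1/4]$ and an odd integer $M\ge10^8\gamma^{-6}$. Let $K,\epsilon>0$ satisfy
$$15M\epsilon\le1,\qquad2^{M^2}e^{-K/2}\le\epsilon/4,\qquad K/\lambda\in\mathbb Q. \tag{3}$$
The last condition only serves to keep all corners rational. Put $\tau=5K/(\gamma^3w)$. We call a block *$(K,\epsilon)$-good* if the following hold.

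- **(G1)** $\big|\log\big(\mathbb P(\sigma=1)/\mathbb P(\sigma=-1)\big)\big|\le2K$.
- **(G2)** $\Delta\ge\gamma+6\sqrt{M\epsilon}$ on positive ports, and $-\Delta\ge\gamma+6\sqrt{M\epsilon}$ on negative ports.
- **(G3)** $\nu(\sqrt M\tau)\le\epsilon$.
- **(G4)** $\kappa w\tau^2\le\epsilon/M$, and every port has volume at least $\tau/\lambda$.

**Theorem 4.2.** *Suppose a $(K,\epsilon)$-good block exists for some parameters as above. Then $(\phi,\lambda)$ is hard. Moreover, for some $c>0$, there are arbitrarily large regions with spectral gap at most $\exp(-|V|^c)$.*

### 4.2 Assemblies of blocks

Fix a good block. For a finite set $\Lambda\subset\mathbb Z^2$, place a copy of it at $v_1\omega_1+v_2\omega_2$ for each $v\in\Lambda$. We use two operations.

- A *link* of type $i$ between neighboring copies opens their $w$ shared ports of type $i$, each with load $K/(\gamma^2w)$.
- A *bias* at $v$ opens the first $w$ bias ports of one sign, with a common load of at most $\tau$.

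We call the resulting region an *assembly*. Write $F_v$, $m_v^\pm$ and $\sigma_v$ for the data of copy $v$. Let $\Xi(\boldsymbol\sigma)$ be the partition function of the assembly restricted to the label vector $\boldsymbol\sigma$, and define $\Xi_B(\pm1)$ likewise. Put
$$\mathcal H(\boldsymbol\sigma)=\sum_v\log\Xi_B(\sigma_v)+\sum_O\lambda\int_O\prod_{v\sim O}m_v^{\sigma_v}(x)\,dx .$$
Here $O$ ranges over the opened parts of ports, and $v\sim O$ over the one or two copies that own the port.

**Lemma 4.3.**

1. *We have $\mathcal H=\mathrm{const}+\sum_{\text{links }uv}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v$, where $J_{uv}$ depends only on the type and $K\le|J_{uv}|\le K/(4\gamma^2)$. It is positive for types 1 and 2 and negative for type 3.*
2. *The bias at $v$ can be chosen so that $h_v$ takes any given value in $[-K/\gamma^2,K/\gamma^2]$. As a function of the load, $h_v$ is $w/2$-Lipschitz.*
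3. *We have $-5|\Lambda|\epsilon/M\le\log\Xi(\boldsymbol\sigma)-\mathcal H(\boldsymbol\sigma)\le2|\Lambda|\epsilon/M$.*
4. *Given $\boldsymbol\sigma$, the joint law of the configurations in the copies is within total variation distance $2\sqrt{|\Lambda|\epsilon/M}$ of the product of their conditional laws in isolation.*
5. *Let $t$ be a signed measure with total variation at most $\sqrt M\tau$ per port. Suppose it is supported on unopened ports that each belong to a single copy, and that $N$ copies are involved. Write $m^{\boldsymbol\sigma}=m_v^{\sigma_v}$ on the ports of $v$. Then*
$$\log\mathbb E\big[e^{\langle t,F_\eta-m^{\boldsymbol\sigma}\rangle}\mid\boldsymbol\sigma\big]\le7|\Lambda|\epsilon/M+2N\epsilon .$$

*Proof.* Write $m^\sigma=\bar m+\sigma\Delta$, where $0\le\bar m\le1$, and $\gamma\le|\Delta|\le1/2$ on ports. Expanding the products gives item 1.

Each of the at most six links at $v$ contributes at most $K/(2\gamma^2)$ to $|h_v|$. By (G1), the term $\log\Xi_B(\sigma_v)$ contributes at most $K$. As the load of a bias grows from $0$ to $\tau$, it shifts $h_v$ continuously by at least $\gamma w\tau=5K/\gamma^2$, in the direction of our choice. This gives item 2.

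For the remaining items, we integrate out the particles in each opened set $O$. These sets do not interact with each other. Each contributes a factor $\Xi_O$ which satisfies
$$A_O-\frac{\kappa\tau^2}2\le\log\Xi_O\le A_O,\qquad A_O=\lambda\int_O\prod_{v\sim O}F_v\le\tau .$$
The upper bound holds by repulsion. The lower bound follows from Jensen's inequality if $\kappa=\sup\phi$, and from $\Xi_O\ge1+A_O$ if $\kappa=1$.

Let $W=\sum_O\log\Xi_O$, and let $\mathbb E_0$ denote the product of the conditional laws. Then $\Xi(\boldsymbol\sigma)=\prod_v\Xi_B(\sigma_v)\cdot\mathbb E_0e^W$. Put $W_0=\mathbb E_0\sum_OA_O$, which is the second sum in $\mathcal H$. By (G4),
$$\mathbb E_0W\ge W_0-5|\Lambda|\epsilon/M .$$

In the other direction, $\sum_OA_O$ is affine in each $F_v$. Its coefficient is a measure of mass at most $\tau$ per port, determined by the other copies. We integrate out the copies one at a time. By (2), each step replaces $F_v$ by $m_v^{\sigma_v}$ at the cost of a factor $e^{2\nu(\tau)}\le e^{2\epsilon/M}$. Hence
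$$\log\mathbb E_0e^W\le W_0+2|\Lambda|\epsilon/M .$$

Together with Jensen's inequality, these two bounds give item 3. They also show that the relative entropy $\log\mathbb E_0e^W-\mathbb E_0W$ is at most $7|\Lambda|\epsilon/M$. Pinsker's inequality then gives item 4. For item 5, repeat the upper bound with $\langle t,F_\eta-m^{\boldsymbol\sigma}\rangle$ added to the exponent. The $N$ affected copies now cost $e^{2\epsilon}$ each, by (G3). ∎

### 4.3 Amplification

**Lemma 4.4.** *From a $(K,\epsilon)$-good block of width $w$ one obtains a $(2K,\epsilon/4)$-good block of width $Mw$. It is an assembly of $M^2$ copies, chosen from a list whose length depends only on $\gamma$ and $M$.*

*Proof.* Let $\Lambda$ be an $M\times M$ square, with all links of types 1 and 2. Choose the biases so that $|h_v|\le K/(8M^2)$ for all $v$. By Lemma 4.3(2), loads that are integer multiples of $\tau\gamma^3/(20M^2)$ suffice. This bounds the number of choices.

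The new periods are $M\omega_1$ and $M\omega_2$. The new incoming and outgoing ports are those that point out of the square. The new bias ports are the unopened bias ports of the top and bottom rows. The new label $\sigma'$ is the majority of the $\sigma_v$. This is a block of width $Mw$ with $\tau'=2\tau/M$. Conditions (3) and (G4) carry over to the parameters $(2K,\epsilon/4)$.

*Alignment.* Let $D$ be the number of links whose two labels differ. By Lemma 4.3(3), the weight of $\boldsymbol\sigma$, relative to the constant vector with the same majority, is at most $e^{-2KD+K/4+1}\le e^{-2KD+K/2}$. Hence
$$\mathbb E\big[e^{KD}\,\mathbb 1_{D\ge1}\mid\sigma'\big]\le2^{M^2}e^{-K/2}\le\epsilon/4. \tag{4}$$
The two constant vectors have weights within a factor $e^{K/4+1}$ of each other. So the two values of $\sigma'$ have probabilities within a factor $e^{K/4+2}$, which gives (G1).

*Contrast.* By Lemma 4.3(4) and (4), the new conditional means on a port differ from those of the copy that owns it by at most $2\sqrt{M\epsilon}+\epsilon/4\le3\sqrt{M\epsilon}$. This gives (G2) with $\epsilon/4$.

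*Noise.* Condition on $\sigma'$, and let $t$ have total variation at most $\sqrt M\tau'$ on each new port. Let $m^{\sigma'}$ denote the old means when all copies have label $\sigma'$. Put
$$Y_1=\langle t,F_\eta-m^{\boldsymbol\sigma}\rangle,\qquad Y_2=\langle t,m^{\boldsymbol\sigma}-m^{\sigma'}\rangle,\qquad Y=Y_1+Y_2 .$$
We must bound $\mathbb E\psi(Y-\mathbb EY)$. Since $\psi$ is even and convex,
$$\mathbb E\psi(Y-\mathbb EY)\le\mathbb E\psi(2Y)\le\tfrac12\mathbb E\psi(4Y_1)+\tfrac12\mathbb E\psi(4Y_2).$$
Lemma 4.3(5), applied to $\pm Mt/2$ with $N\le4M$, gives $\mathbb E\psi(MY_1/2)\le e^{15M\epsilon}-1\le30M\epsilon$. Therefore
$$\mathbb E\psi(4Y_1)\le(8/M)^2\cdot30M\epsilon\le\epsilon/4 .$$

Let $j\le4M$ be the number of boundary sites of the square that carry the minority label. We claim that $D\ge j/8$. If an entire row is in the minority, then more than $M/2$ columns contain both labels, so $D\ge M/2$. The same holds with rows and columns exchanged. Otherwise, every row or column that meets the minority contains both labels. Since every boundary site is an end of a row or a column, we then have $D\ge j/2$. This proves the claim.

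Each copy has $10w$ ports, so
$$|4Y_2|\le40\,w\sqrt M\tau'\,j=\frac{400Kj}{\gamma^3\sqrt M}\le KD .$$
By (4), $\mathbb E\psi(4Y_2)\le\epsilon/4$. This proves (G3) with $\epsilon/4$. ∎

### 4.4 The reduction

*Proof of Theorem 4.2.* We reduce from computing the independence number $\alpha(\Gamma)$ of a planar graph $\Gamma$, which is NP-hard [6]. Suppose $\Gamma$ has at most $n$ vertices. Apply Lemma 4.4 until $K\ge n^5$. This takes $O(\log n)$ rounds. The resulting block has a description of polynomial size, and $K$ and $w$ are polynomial in $n$.

*Layout.* In linear time one can compute a visibility representation of $\Gamma$ on an $O(n)\times O(n)$ grid [19]. Vertices are disjoint vertical segments. Edges are horizontal segments, with disjoint interiors, that meet only the segments of their two endpoints. Scale the picture by 2.

Let $\Lambda_u$ consist of the grid points on the segment of $u$ and the interior grid points of the edges that leave it to the right. These sets are connected and disjoint, and their union $\Lambda$ has $O(n^2)$ sites. Inside each $\Lambda_u$, use all links of types 1 and 2. For each edge of $\Gamma$, use one link of type 3 between the two corresponding sets. Mark one site in each $\Lambda_u$.

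Let $-J$ be the coupling of type 3. Choose the biases so that, up to an error of at most 1,
$$h_v=-J\cdot\#\{\text{type-3 links at }v\}+\frac K{2n}\mathbb 1_{v\text{ is marked}} .$$
This is possible by Lemma 4.3(2).

*Analysis.* We have $\sigma\sigma'+\sigma+\sigma'=4\cdot\mathbb 1_{\sigma=\sigma'=1}-1$. Hence, up to an error $O(n^2)$, the difference $\mathcal H(\boldsymbol\sigma)-\mathcal H(-\mathbf 1)$ consists of:

- a reward of $K/n$ for each marked site with label $+1$;
- a penalty of at least $2K$ for each link of type 1 or 2 with different labels;
- a penalty of at least $4K$ for each link of type 3 with both labels $+1$.

The total reward is at most $K$. So the maximum is attained without penalties, and then the vertices with label $+1$ form an independent set. There are $2^{O(n^2)}$ label vectors, so Lemma 4.3(3) gives
$$\log\Xi_V=\mathcal H(-\mathbf 1)+\frac Kn\,\alpha(\Gamma)+O(n^2). \tag{5}$$
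Since $K/n\ge n^4$, a constant-factor approximation of $\Xi_V$ determines $\alpha(\Gamma)$ for large $n$, once $\mathcal H(-\mathbf 1)$ and $K/n$ are known with sufficient accuracy.

*Removing advice.* The initial block is a fixed finite object. Apart from it, the reduction needs the following data, which depend on $n$ but not on $\Gamma$.

- It needs $O(1)$ bits for each round of Lemma 4.4.
- Sites fall into $O(1)$ classes, according to their incident links and whether they are marked. For each class it needs a bias, whose load can be chosen among polynomially many values.
- Assign each link to its left or lower endpoint. Then $\mathcal H(-\mathbf 1)$ is a sum over sites of a constant that depends only on the class. The reduction needs these constants and $K/n$, each rounded to an integer of polynomial size.

In total, this is $O(\log n)$ bits of advice.

Now suppose that $\Xi_V$ can be approximated efficiently. With the correct advice, we can find satisfying assignments of SAT formulas by self-reduction, with high probability. As in the argument of Karp and Lipton [11], we run this procedure, with a time limit, for all polynomially many advice strings. We accept only if some run returns a satisfying assignment. Thus $\mathrm{NP}=\mathrm{RP}$. Lemma 2.1 extends the conclusion to sampling.

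*Spectral gap.* Let $V$ be the region of the block produced in one round of Lemma 4.4, and let $f=\mathbb 1_{\sigma'=1}$. A birth changes at most one label $\sigma_v$, so it cannot change $f$ when $D=0$. By (4), $\mathcal E(f)\le\lambda|V|\,2^{M^2}e^{-K/2}$. Also, $\mathrm{Var}(f)\ge e^{-K/4-2}/4$. After $k$ rounds, $K$ is of order $2^k$ and $|V|$ is of order $M^{2k}$, which gives the claim. ∎

## 5 Application to weak potentials

In this section, $d\ge2$, the shape $\varphi$ is lower semicontinuous with bounded support, and $z>z_c$. We construct a good block of width 1, first at the level of the mean-field functional.

### 5.1 Instability implies coexistence

**Lemma 5.1.** *There is a profile $a$ with $\|a\|_\infty<z$ and $|\mathcal M(a)|\ge2$.*

*Proof.* Take an unstable profile $\rho$ with $\rho e^{\varphi*\rho}\le z'<z$. Setting it to zero where it is very small preserves both properties. So we may assume that $\rho$ is bounded away from zero on $S=\{\rho>0\}$.

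Maximize $\langle h,\rho\rangle-p(e^h\mathbb 1_S)$ over all functions $h$ on $S$ with $\log\rho\le h\le\log z'$. This set is weak-$*$ compact, and the objective is upper semicontinuous. Let $h$ be a maximizer and put $a=e^h\mathbb 1_S$.

Suppose that $\mathcal M(a)=\{\tilde\rho\}$. By Lemma 2.2(3), almost everywhere, $h=\log\rho$ where $\tilde\rho>\rho$, and $h=\log z'$ where $\tilde\rho<\rho$. In the first case $\tilde\rho\le e^h=\rho$, which is absurd. So $\tilde\rho\le\rho$ almost everywhere. In the second case, we then get
$$\tilde\rho=z'e^{-\varphi*\tilde\rho}\ge z'e^{-\varphi*\rho}\ge\rho,$$
which is also absurd. Hence $\tilde\rho=\rho$. But maximizers are stable, a contradiction. ∎

### 5.2 A skeleton for the ports

The set $U=\{\varphi>0\}$ is open, bounded and symmetric. Choose rational vectors $e_1,\dots,e_d\in U$ whose determinant is, in absolute value, at least $10/11$ of the supremum over $U^d$. We describe positions in this basis. By Cramer's rule, $U\subseteq[-1.1,1.1]^d$.

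Let $L$ be a large multiple of 40, and let $\omega_1=Le_1$ and $\omega_2=Le_2$. The *spine* is the path of points $je_2$ with $|j|\le L/4$.

An *arm* of length $\ell$ from a spine point $y$ in direction $e$ is a path that starts with $y+e$ and $y+2e$. It continues with equally spaced points towards its *tip* $y+\ell e$, which does not belong to the arm. We are free to divide this last stretch into $\ell-2$ or $\ell-3$ steps. For large $\ell$, both step vectors lie in $U$.

The *skeleton* consists of the spine and ten arms:

- two of length $L/2$ from the origin, in directions $\pm e_1$ (type 1);
- two of length $L/4$ that continue the spine at its ends (type 2);
- two of length $L/2$ from $(L/40)e_2$, in directions $\pm e_1$ (type 3);
- four of length $L/4$ from $(jL/40)e_2$ for $j=2,\dots,5$, in direction $e_1$ (bias).

The two tips of type $i$ differ by $\omega_i$. The ports will be small boxes around the tips, with signs as in Definition 4.1.

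**Lemma 5.2.** *There is a profile $a$ with $\|a\|_\infty<z$ and exactly two maximizers $\rho_+$ and $\rho_-$, together with ten ports, such that the following hold.*

1. *A neighborhood of the support of $a$ and the ports satisfy the geometric requirements of Definition 4.1.*
2. *For some $\gamma>0$, the function $\frac12(e^{-\varphi*\rho_+}-e^{-\varphi*\rho_-})$ is at least $2\gamma$ on positive ports and at most $-2\gamma$ on negative ports.*

*Proof.* *Step 1: the core.* Lemma 5.1 gives a profile $a'$ with distinct maximizers $\rho$ and $\rho'$. Let $S=\{\rho\ne\rho'\}$ and
$$a_0=\mathbb 1_S\,a'e^{-\varphi*(\rho\mathbb 1_{S^c})}.$$
For densities $\tilde\rho$ on $S$, the difference $\mathcal G_{a'}(\tilde\rho+\rho\mathbb 1_{S^c})-\mathcal G_{a_0}(\tilde\rho)$ is constant. So $\rho\mathbb 1_S$ and $\rho'\mathbb 1_S$ both lie in $\mathcal M(a_0)$. After discarding a null set, $S$ is contained in the support of $\rho-\rho'$.

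By the Titchmarsh–Lions theorem [10, Theorem 4.3.3], convex hulls of supports add under convolution of compactly supported functions. Hence there is a point $x_0$ with $\varphi*(\rho-\rho')(x_0)\ne0$ whose first coordinate exceeds $\sup_Sx_1+\sup_Ux_1-1/4$. Let $f_-<f_+$ be the minimum and maximum of $(\varphi*\tilde\rho)(x_0)$ over $\tilde\rho\in\mathcal M(a_0)$.

*Step 2: the wires.* Take $L$ much larger than the diameter of $S$. Add to the skeleton the path of points $-je_1-(L/40)e_2$ with $1\le j\le L/4$, and translate $a_0$ so that $x_0$ is its last point. Surround each point of this enlarged skeleton by a cube of small radius $r$. Let $A$ be the union of the cubes and $A_0$ the cube at $x_0$.

By the choice of $x_0$, the set $S$ is disjoint from $A$ and interacts with no cube other than $A_0$. For small $r$, the function $\varphi$ is positive on all differences between consecutive cubes, and between each tip and the last cube of its arm. Cubes whose centers differ by at least 2 in some coordinate do not interact. In particular, item 1 holds for $S\cup A$.

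For a tip $y$, let $n(y)$ be the least $n\ge1$ with
$$I_n(y)=\int_{A_0\times A^{n-1}}\varphi(y-y_n)\,\varphi(y_n-y_{n-1})\cdots\varphi(y_2-y_1)\,dy_1\cdots dy_n>0 .$$
From its second cube on, an arm interacts with nothing except along its own path, and there $\varphi$ is positive throughout. So adding a step to an arm increases $n(y)$ by one at its own tip and changes it at no other tip. Once $r$ is fixed, we can therefore choose the arms so that $n(y)$ is odd at positive tips and even at negative tips.

*Step 3: separating the maximizers.* Let $u=\mathbb 1_S(\varphi*\mathbb 1_{A_0})$ and $\ell(\rho)=\langle u,\rho\rangle/|A_0|$. For $\theta\in[0,2]$ and small $\delta>0$, put
$$a_\theta=a_0e^{\delta\theta u}+\delta\mathbb 1_A .$$
Fix a density $\rho\le a_\theta$ on $S$ and maximize $\mathcal G_{a_\theta}$ over the density on $A$. The result is
$$\mathcal G_{a_0}(\rho)+\delta\,\Psi_\theta(\rho)+\delta|A\setminus A_0|+O(\delta^2),\qquad\Psi_\theta(\rho)=\int_{A_0}\big(e^{-\varphi*\rho}+\theta\,\varphi*\rho\big).$$
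As $\delta\to0$, the elements of $\mathcal M(a_\theta)$ therefore accumulate only at maximizers of $\Psi_\theta$ within $\mathcal M(a_0)$, uniformly in $\theta$.

The functions $\varphi*\rho$ with $\rho\le z$ are equicontinuous. So, as $r\to0$, we have uniformly
$$\ell(\rho)=(\varphi*\rho)(x_0)+o(1),\qquad\Psi_\theta(\rho)/|A_0|=e^{-\ell(\rho)}+\theta\ell(\rho)+o(1).$$
On $[f_-,f_+]$, the function $t\mapsto e^{-t}+\theta t$ is strictly convex. It is decreasing for $\theta=0$ and increasing for $\theta=2$.

Choose $r$ small, then the arms as in Step 2, and then $\delta$ small. For every $\theta\in[0,2]$, no maximizer then has $\ell$ in the closed middle third of $[f_-,f_+]$. Call a maximizer *high* or *low* according to its side. All maximizers are low for $\theta=0$ and high for $\theta=2$.

By Lemma 2.2(2), the same holds for $a_\theta e^h$ whenever $\|h\|_\infty$ is small. The set of $\theta$ with a high maximizer and the set with a low maximizer are both closed, and they cover $[0,2]$. So, for each such $h$, some $\theta$ has maximizers of both kinds.

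*Step 4: exactly two maximizers.* Let $c=(f_-+f_+)/2$. Consider
$$P(h)=\min_{\theta\in[0,2]}\big[p(a_\theta e^h)-\delta\theta|A_0|c\big]$$
for $h$ in a small ball in the space of continuous functions on a cube containing $S\cup A$. This function is convex and continuous. By Mazur's theorem [16, Theorem 1.20], it is Gateaux differentiable at some $h$. Take $\theta$ from Step 3 for this $h$, and let $a=a_\theta e^h$.

Let $\rho_+\in\mathcal M(a)$ be high and $\rho_-\in\mathcal M(a)$ be low. Let $\bar\rho$ be their convex combination with $\ell(\bar\rho)=c$. For all $h'$ and $\theta'$,
$$p(a_{\theta'}e^{h'})-\delta\theta'|A_0|c\ \ge\ p(a)-\delta\theta|A_0|c+\langle h'-h,\bar\rho\rangle .$$
So $\bar\rho$ is a subgradient of $P$ at $h$, and hence it does not depend on the choice of $\rho_\pm$. A third maximizer would therefore be collinear with $\rho_+$ and $\rho_-$. This is excluded by Lemma 2.2(4).

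*Step 5: the signs.* Let $f=\varphi*(\rho_+-\rho_-)$ and $f_0=\varphi*\big((\rho_+-\rho_-)\mathbb 1_S\big)$. The function $f_0$ vanishes at the tips and on $A\setminus A_0$. On $A_0$ it is at least $(f_+-f_-)/4$, by Step 3 and equicontinuity.

On $A$, the equation $\rho_\pm=ae^{-\varphi*\rho_\pm}$ gives $\rho_+-\rho_-=-gf$, where
$$\tfrac12e^{-z\|\varphi\|_1}\delta\le g\le2\delta .$$
Extend $g$ by zero. Then $f=f_0-\varphi*(gf)$, which we solve by a Neumann series. At a tip $y$, its $n$-th term has sign $(-1)^n$, and its size is comparable to $\delta^nI_n(y)$ with constants independent of $\delta$. The terms beyond $n(y)$ sum to $O(\delta^{n(y)+1})$.

For small $\delta$, the sign of $f(y)$ is therefore $(-1)^{n(y)}$. So $e^{-\varphi*\rho_+}-e^{-\varphi*\rho_-}$ has the required sign at every tip. By continuity, item 2 holds on small boxes around the tips. ∎

### 5.3 From the mean-field functional to a block

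We use the following form of the classical mean-field limit.

**Lemma 5.3.** *Let $a$ be a profile, and suppose $a_\beta=ae^{h_\beta}$ with $\|h_\beta\|_\infty\to0$ as $\beta\to0$. Under the Gibbs measure with intensity $a_\beta/\beta$ and potential $\beta\varphi$, the measure $\beta\eta$ lies in any given weak neighborhood of $\mathcal M(a)$ with probability tending to 1.*

*Proof.* Let $Q(\rho)=\frac12\iint\varphi(x-y)\,\rho(dx)\rho(dy)$. It is nonnegative and weakly lower semicontinuous. The Gibbs measure is the Poisson process of intensity $a_\beta e^{\beta\varphi(0)/2}/\beta$, reweighted by $e^{-Q(\beta\eta)/\beta}$.

Under this Poisson process, $\beta\eta$ satisfies the large deviation upper bound with speed $1/\beta$ and good rate function $I(\rho)=\int(\rho\log(\rho/a)-\rho+a)$ [3, Theorem 4.5.3]. By Varadhan's upper bound [3, Lemma 4.3.6], a closed set $C$ has total weight at most $\exp(-(\inf_C(I+Q)-o(1))/\beta)$.

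Jensen's inequality, applied with a Poisson process of intensity $\rho/\beta$ for $\rho\in\mathcal M(a)$, shows that the whole space has weight at least $\exp(-(\min(I+Q)+o(1))/\beta)$. Finally, $I+Q=\int a-\mathcal G_a$ has compact level sets. So its infimum over a closed set disjoint from $\mathcal M(a)$ exceeds its minimum. ∎

*Proof of Theorem 1.1(b).* Take $a$, $\rho_\pm$, the ports and $\gamma$ from Lemma 5.2. We may assume that $\gamma\le1/4$ is rational. Choose a continuous function $u$ and a number $c$ with $\langle u,\rho_-\rangle<c<\langle u,\rho_+\rangle$. Define $\sigma(\eta)=+1$ if $\beta\langle u,\eta\rangle>c$, and $\sigma(\eta)=-1$ otherwise.

Consider the intensity $ae^{su}/\beta$. For fixed $s>0$, every $\rho\in\mathcal M(ae^{su})$ satisfies $\langle u,\rho\rangle\ge\langle u,\rho_+\rangle$. So $\mathbb P(\sigma=1)\to1$ as $\beta\to0$, by Lemma 5.3. Likewise, $\mathbb P(\sigma=1)\to0$ for fixed $s<0$. By continuity, there are $s_\beta\to0$ with $\mathbb P(\sigma=1)=1/2$.

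For this choice, Lemma 5.3 shows that $\beta\eta-\rho_\sigma\to0$ weakly in probability. We claim that
$$\sup_{x\text{ in a port}}\ \mathbb E\,\big|F_\eta(x)-e^{-\varphi*\rho_\sigma(x)}\big|\to0. \tag{6}$$
If $\varphi$ is replaced by a continuous function $\varphi'$ of bounded support, then $\varphi'*(\beta\eta-\rho_\sigma)\to0$ uniformly on the ports, in probability. The process has intensity at most $z/\beta$, so this replacement causes an expected error of at most $2z\|\varphi-\varphi'\|_1$ at each $x$. This proves (6).

Now fix $\beta$ and any $\lambda\ge z/\beta$. Since $ae^{s_\beta u}/\beta\le\lambda$, there are regions $B_k$, inside the neighborhood from Lemma 5.2, such that $\lambda\mathbb 1_{B_k}\to ae^{s_\beta u}/\beta$ weak-$*$ in $L^\infty$. Their tensor powers converge weak-$*$ as well. Hence the Gibbs expectation of every bounded measurable function converges. For the functions in (6), the convergence is uniform in $x$, because they depend continuously on $x$ in $L^1$ for each particle number.

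So, for all small $\beta$ and all $\lambda\ge z/\beta$, there is a block of width 1 in which $\mathbb P(\sigma=1)$ is as close to $1/2$ as we like, and the left side of (6) is as small as we like.

Fix $M$, then a small $\epsilon$, then a large $K_0$, so that $6\sqrt{M\epsilon}<\gamma$ and the inequalities in (3) hold for all $K\ge K_0$. Given $\lambda$, pick $K\in[K_0,2K_0]$ with $K/\lambda$ rational. Then $\tau$ is bounded independently of $\beta$ and $\lambda$.

Condition (G1) is clear, and (G2) follows from (6) and Lemma 5.2. For (G3), the variables $\langle t,F_\eta-m^\pm\rangle$ are uniformly bounded and, by (6), uniformly small in mean. Condition (G4) holds for small $\beta$, because $\kappa\le\beta\sup\varphi$ and $\lambda\ge z/\beta$. Theorem 4.2 completes the proof. ∎

*Proof of Corollary 1.3.* Let $\varphi$ be the indicator of the set where $\big||x_1|-1\big|<\delta$ and $|x_i|<1$ for $i\ge2$. Testing with the frequency $\xi=(\pi,0,\dots,0)$ gives $q\ge\cos(\pi\delta)\|\varphi\|_1$. By Proposition 1.2, $z_c\|\varphi\|_1<e+\varepsilon$ for small $\delta$. Apply Theorem 1.1(b) with $z=(e+\varepsilon)/\|\varphi\|_1$, and use $C_{\beta\varphi}\le\beta\|\varphi\|_1$. ∎

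## 6 Application to hard spheres

*Proof of Theorem 1.4.* Take the skeleton of Section 5.2 in the plane, with $e_1,e_2$ the standard basis scaled by $0.73$, and with $L$ large. It is a tree. Consecutive points, including the tips, are at distance less than $0.735$. All other pairs are at distance at least $0.73\sqrt2>1.03$.

Color the points of the skeleton alternately with the classes 1 and 2. Choose the number of steps in each arm so that its last point has class 2 if its tip is positive, and class 1 if its tip is negative.

Take a $w\times w$ array of translates of the skeleton. Add, as vertices of class 1, the tips of types 1 and 2 that are shared by two translates. This gives a connected graph $\Gamma_0$ of maximum degree at most 4, which is bipartite with respect to the two classes.

Let $P\subset\mathbb R^{d-2}$ be a region inside the ball of radius $1/3$ that fills at least half of it. For $d=2$, omit this factor. The *cell* of a point is $Q\times P$, where $Q$ is the square of side $0.003$ around the point. Since $0.74^2+4/9<1$, two particles in the same cell or in consecutive cells always overlap. Particles in any other two cells never do.

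The ports are the cells of the tips of types 1, 2 and 3 that point out of the array, and the cells of the bias tips in the top row. The periods are $wLe_1$ and $wLe_2$. The region $B$ consists of a part of the cell of each vertex $v$ of $\Gamma_0$. We choose its volume so that $\lambda$ times it equals $\zeta^{\deg v}$, up to an arbitrarily small error that keeps the corners rational. Let $\sigma=+1$ if a fixed vertex of class 1 is occupied, and $\sigma=-1$ otherwise. This defines a block of width $w$.

The occupied cells form an independent set $I$ of $\Gamma_0$, whose weight is $\zeta$ to the power of the number of edges that meet $I$. This exponent is maximal exactly when $I$ meets every edge. As $\Gamma_0$ is connected, this means that $I$ is one of the two classes. So, as $\zeta\to\infty$, the law of $I$ tends to the uniform law on the two classes.

On a port, $F_\eta$ is the indicator that the last cell of the corresponding arm is empty. Hence $\Delta\to1/2$ on positive ports, $\Delta\to-1/2$ on negative ports, and $\nu(s)\to0$ for every fixed $s$.

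Put $\gamma=1/4$, and fix $M$, $\epsilon$ and $K_0$ as in the proof of Theorem 1.1(b). Then choose $w$ so large that $w\tau^2=25K^2/(\gamma^6w)\le\epsilon/M$ for all $K\le2K_0$. Finally, choose $\zeta$ so large that (G1)–(G3) hold. None of these choices depends on $d$.

It remains to ensure that the cells are large enough, which requires $\lambda|Q||P|\ge\max\{\zeta^4,\tau\}$. The unit ball of $\mathbb R^{d-2}$ has volume $dC_\phi/(2\pi)$, so $|P|\ge3^{-d}C_\phi$. The requirement therefore holds when $\lambda C_\phi\ge C\,3^d$ for an absolute constant $C$. Theorem 4.2 completes the proof. ∎
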